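\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\mass}{\mathfrak{m}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bD}{\mathbf{D}}
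\newcommand{\eps}{\varepsilon}
\newcommand{\gtil}{\widetilde{g}}
\newcommand{\mutil}{\widetilde{\mu}}
\newcommand{\gbar}{\overline{g}}
\newcommand{\scal}{\mathrm{Scal}}
\newcommand{\ric}{\mathrm{Ric}}
\DeclareMathOperator{\hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\sym}{sym}

\begin{document}

\title{Fill-ins with maximal total mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the Shi--Tam inequality, a strictly convex domain in $\bR^n$ has the largest total mean curvature among all mean convex fill-ins of its boundary with non-negative scalar curvature. For $n\geq4$ this says nothing about most nearby boundary metrics, since they have no Euclidean embedding. We show that every metric close to that of a strictly convex hypersurface bounds a Ricci-flat metric on the ball, and that this is the unique fill-in of maximal total mean curvature. The competing fill-ins may have any topology, and need be neither spin nor close to the Ricci-flat one.
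\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Brown--York mass of a compact Riemannian manifold compares the total mean curvature of its boundary with that of a Euclidean domain having the same boundary metric. Let us call a compact connected manifold with non-negative scalar curvature and positive boundary mean curvature a \emph{fill-in} of its boundary. Shi and Tam \cite{ShiTam} proved that a strictly convex domain in $\bR^n$ has larger total mean curvature than any other fill-in of its boundary. They attach a quasi-spherical end in the sense of Bartnik \cite{Bartnik93} and apply the positive mass theorem \cite{SY79,Witten81}, which is now known in all dimensions without a spin assumption \cite{BW}. The convexity assumption was relaxed in \cite{EMW}.

For $n=3$ the solution of the Weyl problem \cite{Nirenberg} provides a Euclidean domain for every boundary metric of positive curvature. For $n\geq4$ the Gauss equation determines the second fundamental form of a convex hypersurface, so the Codazzi equations become a constraint on its metric. Already a slightly squashed three-sphere has no isometric embedding in $\bR^4$, and the Shi--Tam inequality then has nothing to compare with.

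Mantoulidis and Miao \cite{MM} replaced the Euclidean reference term by
\[
\Lambda(\Sigma,\gamma)=\sup\Big\{\int_\Sigma H^g\,d\mu^\gamma \Bigm| (N,g)\text{ is a fill-in of }(\Sigma,\gamma)\Big\}.
\]
Gromov conjectured that this number is always finite, see \cite{Gromov}. For spheres this was proved by Shi, Wang, and Wei \cite{SWW}, and general upper bounds were recently found by B\"ar \cite{Baer} and by Frenck, Hanke, and Hirsch \cite{FHH}. These results leave open what the value of $\Lambda$ is and whether it is attained. For $n\geq4$ we know of no open set of metrics for which either question has been answered.

There is a natural candidate for a maximizer, since the critical points of total mean curvature among scalar-flat fill-ins are Ricci-flat \cite{MST}. Two obstacles stand in the way. First, the Dirichlet problem for Ricci-flat metrics is not elliptic \cite{Anderson}, although Witten \cite{Witten21} observed that its linearization behaves better when the boundary is convex. Second, a second variation argument only compares a critical metric with its neighbours. Results of this local kind are due to Dahl and Kr\"oncke \cite{DK} for Einstein manifolds and to An and Huang \cite{AH26} for static exterior regions. A general fill-in has unknown topology and no bounds on its geometry.

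In this paper we answer both questions on a neighbourhood of every strictly convex hypersurface $\Sigma\subset\bR^n$. We prove that each metric $\gamma$ close to the induced one bounds a Ricci-flat metric $b$ on the ball, and that
\[
\int_\Sigma H^g\,d\mu^\gamma\leq\int_\Sigma H^b\,d\mu^\gamma
\]
for every fill-in $(N,g)$, with equality only for $b$ itself. Thus the Brown--York mass has a Ricci-flat reference for which it is positive and rigid. A weighted form of the inequality holds for all nearly flat static vacuum references. The precise statements are Theorems \ref{thmA} and \ref{thmB}.

Our results are perturbative in the boundary metric, and we do not determine $\Lambda$ far from convex hypersurfaces. Some restriction on the reference is necessary, since certain product metrics on $S^1\times S^2$ have several Ricci-flat fill-ins with different total mean curvatures \cite{York}.

The strategy comes from the work of Dahl, Gicquaud, and Sakovich \cite{DGS} on asymptotically hyperbolic manifolds with small mass, which builds on \cite{Lee}. They deform the metric using a cut-off function, restore the scalar curvature conformally, and apply the positive mass theorem to the result. The first variation of the mass is given by the static tensor of the metric, and the second variation is bounded uniformly. We use a deformation which subtracts the reference metric from the fill-in, so that the reference itself becomes flat. Staticity cancels the first order terms, and it remains to control those of second order.

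The first complication is that in \cite{DGS} the deformation lives in a region with a priori estimates, while our fill-ins contain no such region. We therefore add a second deformation which increases the scalar curvature everywhere, by the squared Hessians of certain coordinate functions. These functions come from minimal graphs, an idea due to Wang and Zhang \cite{WZ} which rests on an identity of Schoen and Yau \cite{SY81}. We iterate the construction with a fixed measure, as in the Schoen--Yau descent, so that all coordinates are controlled at once. The reference is then subtracted only where the coordinates are almost isometric, a set which also plays a central role in the work of Dong and Song \cite{DS}.

The second complication is that the reference does not extend to a static end. Its extension produces an error in a shell around $\Sigma$. To absorb this error we prove that the coordinates are close to a rigid motion on the shell, in the spirit of \cite{FJM}, even though the quasi-spherical metric there may be very degenerate.

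Section \ref{secPrel} contains the facts we need about weighted manifolds, graphs, and foliations. In Section \ref{secMain} we state Theorem \ref{thmA}, derive a priori estimates, and prove the theorem from three lemmas and a proposition, whose proofs follow. Section \ref{secRF} solves the Dirichlet problem and contains Theorem \ref{thmB} with its consequences. The coordinates are constructed in Appendix \ref{secGraphs}, and a gluing result is proved in Appendix \ref{secGlue}.

\section{Preliminaries}\label{secPrel}

We fix $n\geq3$, $\alpha\in(0,1)$, and $\tau=\frac{n-2}{2}+\frac14$. The weighted H\"older space $C^{k,\alpha}_{-\tau}$ consists of tensors whose $j$th derivatives are $O(r^{-\tau-j})$. The Euclidean metric is $\delta$, and the measure of a metric $g$ is $\mu^g$.

\subsection{The mass of a weighted manifold}

For a metric $g$ and a smooth measure $\mu=e^{-f}\mu^g$, Perelman's scalar curvature is
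\[
S(g,\mu)=\scal^g+2\Delta^g f-|df|^2 .
\]
We call a connected $(M,g,\mu)$ \emph{asymptotically flat} if outside a compact set there is a chart $y$ onto the exterior of a ball in which $\mu=\theta\,dy$ and $g-g_\infty,\ \theta-1\in C^{2,\alpha}_{-\tau}$, for a constant metric $g_\infty$. When $S$ is integrable, the mass is
\begin{equation}\label{eqMass}
\mass(g,\mu)=-\lim_{r\to\infty}\int_{|y|=r}\big(\partial_jg^{ij}+2g^{ij}\partial_j\log\theta\big)\frac{y_i}{|y|}\,\theta\,dA .
\end{equation}
If $g_\infty=\delta$, then $\mass(g)=\mass(g,\mu^g)$ is $2(n-1)\omega_{n-1}$ times the ADM mass, and is independent of the chart \cite{Bartnik86}.

We use the positive mass theorem in the following form: a complete manifold with finitely many asymptotically flat ends and non-negative integrable scalar curvature has non-negative ADM mass at each end. See \cite{BW} and \cite[Section 2.2]{WZ}; the non-orientable case follows by passing to a double cover.

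A function $w$ is \emph{admissible} if it is non-negative, Lipschitz, and satisfies $|w-1|+r|dw|=O(r^{-\tau})$. We set
\[
Q(w)=\int_M\big(4|dw|_g^2+S(g,\mu)w^2\big)\,d\mu .
\]
The next lemma is a version of the weighted positive mass theorem \cite{BO,LLS}.

\begin{lemma}\label{lmPMT}
Let $(M,g,\mu)$ be asymptotically flat, with $S$ integrable and $g_\infty$ a multiple of $\delta$. Suppose there are $c,C>0$ such that $Q(w)\geq c\int|dw|^2d\mu-C$ for all admissible $w$. Then $Q(w)\leq\mass(g,\mu)$ for some admissible $w$.
\end{lemma}

\begin{proof}
Take $w=|1+\lambda\varphi|$ and let $\lambda\to\infty$. This gives $Q(\varphi)\geq c\int|d\varphi|^2d\mu$ for all Lipschitz $\varphi$ with $|\varphi|+r|d\varphi|=O(r^{-\tau})$. Hence the operator $-4\divg_\mu\nabla+S$ from $C^{2,\alpha}_{-\tau}$ to $C^{0,\alpha}_{-\tau-2}$, which has index zero, is invertible. So there is a solution of $4\divg_\mu\nabla w=Sw$ with $w-1\in C^{2,\alpha}_{-\tau}$, and it is the unique minimizer of $Q$ with this decay. Since $Q(|w|)=Q(w)$ we have $w\geq0$, and $w>0$ by the maximum principle.

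The pair $(g,w^2\mu)$ has $S=0$ and mass $\mass(g,\mu)-Q(w)$. After rescaling the chart and the measure we may assume $g_\infty=\delta$. Write $w^2\mu=e^{-f}\mu^g$. The metric $e^{-2f/(n-1)}g$ has the same mass as the pair, and its scalar curvature is $\frac1{n-1}e^{2f/(n-1)}|df|^2$. The positive mass theorem now applies.
\end{proof}

\subsection{Graph coordinates}

For a function $\phi$ on $(M,g,\mu)$ we set
\[
W=(1+|d\phi|^2)^{1/2},\qquad Y=W^{-1}\nabla\phi,\qquad \varkappa=\divg_\mu Y,\qquad \gbar=g+d\phi^2 .
\]

\begin{lemma}\label{lmGraph}
We have
\begin{equation}\label{eqGraph}
S(\gbar,\mu)=S(g,\mu)+|W^{-1}\hess\phi|_{\gbar}^2+|d\log W|^2_{\gbar}+\varkappa^2+2Y(\varkappa).
\end{equation}
If $(M,g,\mu)$ is asymptotically flat, $\varkappa=0$, and $d\phi$ is constant modulo $C^{2,\alpha}_{-\tau}$, then $\mass(\gbar,\mu)=\mass(g,\mu)$.
\end{lemma}

\begin{proof}
The graph of $\phi$ in $M\times\bR$ has metric $\gbar$, downward unit normal $\nu$, second fundamental form $A=W^{-1}\hess\phi$, and weighted mean curvature $\varkappa$. Let $\cL=\Delta^{\gbar}-\gbar(df,d\,\cdot)$ and $K=(\ric+\hess f)(\nu,\nu)$. The Gauss equation gives
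\[
S(\gbar,e^{-f}\mu^{\gbar})=S(g,\mu)-2K+\varkappa^2-|A|^2 .
\]
The variation of $\varkappa$ through the vertical translates of the graph gives
\begin{equation}\label{eqJacobi}
W\cL(W^{-1})+|A|^2+K=-Y(\varkappa).
\end{equation}
Since $\mu=W^{-1}e^{-f}\mu^{\gbar}$, we also have
\[
S(\gbar,\mu)=S(\gbar,e^{-f}\mu^{\gbar})-2W\cL(W^{-1})+|d\log W|_{\gbar}^2 .
\]
These three identities yield \eqref{eqGraph}.

Next, $\gbar^{ij}=g^{ij}-Y^iY^j$, so the vector field whose flux is taken in \eqref{eqMass} changes by
\[
\theta(Y^j\partial_jY^i-Y^i\partial_jY^j)+2Y^i\partial_j(\theta Y^j).
\]
The last term vanishes. If $Y_\infty$ is the limit of $Y$, the first term equals $\partial_j(Y_\infty^jY^i-Y_\infty^iY^j)+O(r^{-2\tau-1})$, and its flux tends to zero.
\end{proof}

Let $t=t(n)>0$ be the constant of Proposition \ref{propGraphs}. We call a map $u:M\to\bR^n$ a system of \emph{graph coordinates} for $g$ if, for each $k$, the function $tu^k$ satisfies $\varkappa=0$ with respect to the pair
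\[
\Big(g+t^2\sum_{j<k}(du^j)^2,\ \mu^g\Big).
\]
The map $u$ need not be a local diffeomorphism. From now on $\gbar=g+t^2u^*\delta$. Applying Lemma \ref{lmGraph} $n$ times, we obtain for asymptotically flat $g$ and $u$ as in Proposition \ref{propGraphs} that
\begin{equation}\label{eqIter}
S(\gbar,\mu^g)=\scal^g+\cA,\qquad \mass(\gbar,\mu^g)=\mass(g).
\end{equation}
Here $\cA\geq0$ is the sum of the squared norms in \eqref{eqGraph}.

Where $du$ is invertible, let $z$ be the matrix of $g$ in the coordinates $u$, and let $\mu^u$ be the pull-back of Lebesgue measure. Then
\begin{equation}\label{eqA}
\cA\,\mu^g=\sA(z)(\partial z,\partial z)\,\mu^u
\end{equation}
for a quadratic form $\sA(z)$ depending smoothly on $z$. This form is positive definite. Indeed, if $\cA=0$ at a point, then $\hess^gu^1=0$ there, so adding $t^2(du^1)^2$ does not change the connection at that point. By induction all $\hess^g u^k$ vanish there, which means that $\partial z=0$.

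\subsection{Changing the lapse of a foliation}

Let $g=\lambda^2ds^2+\gamma_s$. The leaves $\Sigma_s$ have unit normal $\nu=\lambda^{-1}\partial_s$, second fundamental form $A$, and mean curvature $H$. Operators on the leaves are marked by $\top$. We set
\[
P=H^2-|A|^2,\qquad B=\scal^{\gamma_s}-\scal^g-2\lambda^{-1}\Delta^\top\lambda .
\]
For a positive function $a$ let $g_a=a^2\lambda^2ds^2+\gamma_s$. The Gauss equation and the variation formula for $H$ give $B=|A|^2+H^2+2\nu(H)$. Applying this to both $g$ and $g_a$, we find
\begin{equation}\label{eqLapse}
\scal^{g_a}=\scal^g+(1-a^{-2})B+2a^{-3}H\nu(a)-2a^{-1}\lambda^{-2}\divg^\top(\lambda^2\nabla^\top a).
\end{equation}
The same two formulas show that, for any function $V$,
\begin{equation}\label{eqTotal}
\frac{d}{ds}\int_{\Sigma_s}VH=\int_{\Sigma_s}\lambda\Big(H\nu(V)-\Delta^\top V+\tfrac12V(\scal^{\gamma_s}-\scal^g+P)\Big).
\end{equation}

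We will twice need the following remark. Let $\phi$ be smooth and vanish to infinite order on $\Sigma_0$, and let $\eta_j(s)$ be a dyadic partition of unity. Then $\psi(s)=\sum_j\eta_j(s)\sup_{\operatorname{supp}\eta_j}|\phi|$ is smooth, vanishes to infinite order at $0$, and satisfies $\psi\geq|\phi|$ and $\|\psi\|_{C^k}\leq C_k\|\phi\|_{C^k}$ on bounded intervals. We call $\psi$ a \emph{flat majorant} of $\phi$.

\section{Fill-ins with nearly Euclidean boundary}\label{secMain}

Let $\Omega\subset\bR^n$ be a bounded domain containing the origin, whose boundary $\Sigma$ is smooth and has positive definite second fundamental form. We write $E=\bR^n\setminus\Omega$. Mean curvatures are taken with respect to the outward normal.

\begin{definition}
For $\eps>0$, the class $\cR(\eps)$ consists of the pairs $(b,V)$ such that
\begin{itemize}
\item $b$ is a smooth metric and $V$ is a smooth function on $\overline\Omega$;
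\item $V\ric^b=\hess^bV$ and $\Delta^bV=0$;
\item $\|b-\delta\|_{C^8}+\|V-1\|_{C^8}\leq\eps$.
\end{itemize}
\end{definition}

\begin{maintheorem}\label{thmA}
There is $\eps=\eps(\Omega)>0$ with the following property. Let $(b,V)\in\cR(\eps)$, and let $\gamma$ be the metric induced by $b$ on $\Sigma$. Then every fill-in $(N,g)$ of $(\Sigma,\gamma)$ satisfies
\[
\int_\Sigma V(H^b-H^g)\,d\mu^\gamma\geq0 .
\]
Equality holds if and only if the identification of the boundaries extends to an isometry from $(N,g)$ to $(\overline\Omega,b)$.
\end{maintheorem}

In the rest of this section the positive constants $c$ and $C$, and those implicit in pointwise estimates involving $\eps$, depend only on $\Omega$. We decrease $\eps$ finitely many times without comment.

\subsection{A priori estimates}

We first extend the reference to all of $\bR^n$.

\begin{lemma}\label{lmExtend}
There are a foliation of $E$ by convex hypersurfaces $\Sigma_s$, $s\geq0$, with $\Sigma_0=\Sigma$, and a number $s_*\geq4$, such that every $(b,V)\in\cR(\eps)$ has a smooth extension to $\bR^n$ with the following properties.
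\begin{enumerate}
\item $\|b-\delta\|_{C^5_{-\tau}}+\|V-1\|_{C^5_{-\tau}}\leq C\eps$, and $\scal^b\geq0$.
\item For $s\geq s_*$ we have $s=|x|$, $b=V^{-2}ds^2+s^2g_{S^{n-1}}$, and $V^2=1-2ms^{2-n}$ with $m\geq0$.
\item On the leaves, $(1+s)H^b$, $(1+s)^2B$, and $(1+s)^2(VP+2H^b\nu(V))$ are at least $c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p_0$ be the support function of $\Omega$. Let $\eta$ be a cut-off function which equals $1$ on $[0,1]$ and $0$ for $s\geq s_*-1$, and let $\Sigma_s$ have support function $s+\eta(s)p_0$. The radii of curvature of $\Sigma_s$ are comparable to $1+s$, and the Euclidean lapse is $1+\eta'p_0$. If $|\eta'|$ is small enough, we get a foliation for which (3) holds with $(b,V)=(\delta,1)$.

Extend $b$ to a smooth metric $b_1$ which is Euclidean for $s\geq1$ and satisfies $\|b_1-\delta\|_{C^8}\leq C\eps$. Let $\psi$ be a flat majorant of $\scal^{b_1}$, supported in $[0,3]$. Let $\eta_1$ increase from $0$ to $1$ on $[s_*-1,s_*]$, and solve
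\[
a'=C\psi-\eta_1\frac{n-2}{2s}(a^3-a),\qquad a(0)=1 .
\]
Then $a\geq1$. On $E$ we set $b=(b_1)_a$. By \eqref{eqLapse} this metric has non-negative scalar curvature if $C$ is large, and it is a Schwarzschild metric for $s\geq s_*$. Finally, extend $V$ so that $V=1/a$ for $s\geq s_*$. Properties (1) and (2) are clear, and (3) persists for small $\eps$.
\end{proof}

The static tensor of the extension is
\[
T=\hess^bV-(\Delta^bV)b-V\big(\ric^b-\tfrac12\scal^b\,b\big).
\]
As in \cite{DGS}, it enters as a gradient: the first variation of $\int V\scal\,d\mu$ at $b$ in a compactly supported direction $h$ is $\int\langle T,h\rangle\,d\mu^b$. The Bianchi identity gives $\divg^bT=\frac12\scal^b\,dV$.

Both $T$ and $\scal^b$ are supported in the shell $E_*=\{0\leq s\leq s_*\}$, and have $C^2$ norm at most $C\eps$. Let $\beta=s^2(s_*-s)^2$ on $E_*$ and $\beta=0$ elsewhere. Then $\beta$ is of class $C^{1,1}$, and
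\begin{equation}\label{eqBeta}
|T|+|\scal^b|\leq C\eps\beta .
\end{equation}
We also write $\sigma=\min\{s,1\}$ and $q=V\scal^b-2T(\nu,\nu)$.

The next lemma adapts the monotonicity formulas of \cite{ShiTam,LuMiao} to a background which is not static.

\begin{lemma}\label{lmQS}
For every smooth $H'>0$ on $\Sigma$ there is a smooth $v>0$ on $E$ such that $b_v$ is asymptotically flat, has scalar curvature $\scal^b$, and induces the mean curvature $H'$ on $\Sigma$. With
\[
\cI=\int_E\frac{(v-1)^2}{(1+s)^2v}\,d\mu^b,\qquad \bi^2=\frac{(v-1)^2}{v}+\sigma|\nabla^\top v|^2,
\]
we have
\begin{equation}\label{eqQS1}
v\leq C\sigma^{-1/2},\qquad \int_{E_*}\bi^2\,d\mu^b\leq C\cI,
\end{equation}
and
\begin{equation}\label{eqQS2}
\mass(b_v)-\mass(b)\leq2\int_\Sigma V(H^b-H')\,d\mu^\gamma-c\cI+\int_{E_*}q(v-1)\,d\mu^b .
\end{equation}
\end{lemma}

Note that the constants do not depend on $H'$. As for the barriers in \cite{DGS}, the upper bound on $v$ is an effect of the nonlinearity. There is no corresponding uniform lower bound.

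\begin{proof}
By \eqref{eqLapse} we must solve
\begin{equation}\label{eqPar}
H^b\nu(v)=v^2\lambda^{-2}\divg^\top(\lambda^2\nabla^\top v)+\tfrac12B(v-v^3),\qquad v|_\Sigma=H^b/H' .
\end{equation}
Since $H^b$ and $B$ are positive, the maximum principle keeps $v$ between two positive constants, so the solution exists for all $s$. For $s\leq1$ we have $\partial_sv\leq-c(v^3-v)$ at a maximum on a leaf where $v>1$. Hence $v^{-2}\geq1-e^{-2cs}$ there, and the first bound in \eqref{eqQS1} follows.

For $s\geq s_*$ the ordinary differential equation obtained by dropping the diffusion term is $v'=\frac{n-2}{2sV^2}(v-v^3)$. Comparison with it gives $v-1=O(s^{2-n})$, and Schauder estimates give the decay of the derivatives.

Let $e(v)=\log v+v^{-1}-1$, so that $0\leq e(v)\leq(v-1)^2/v$. Multiplying \eqref{eqPar} by $\lambda^2(v-1)/v^2$ gives
\[
\lambda H^b\,\partial_se(v)\leq(v-1)\divg^\top(\lambda^2\nabla^\top v).
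\]
Multiply by a non-negative compactly supported function of $s$ which equals $\sigma$ on $[0,s_*]$, and integrate by parts. This proves the second bound in \eqref{eqQS1}.

In the metric $b_v$ the leaves have lapse $v\lambda$ and second fundamental form $A/v$. We subtract \eqref{eqTotal} for $b_v$ from \eqref{eqTotal} for $b$, and use
\begin{gather*}
\scal^{\gamma_s}-\scal^b=P-2\ric^b(\nu,\nu),\\
T(\nu,\nu)=-H^b\nu(V)-\Delta^\top V-V\ric^b(\nu,\nu)+\tfrac12V\scal^b .
\end{gather*}
The result is
\[
2\frac{d}{ds}\int_{\Sigma_s}VH^b(1-v^{-1})=\int_{\Sigma_s}\lambda\Big(q(v-1)-\big(VP+2H^b\nu(V)\big)\frac{(v-1)^2}{v}\Big).
\]
A metric $f^2ds^2+s^2g_{S^{n-1}}$ with $f-1=O(s^{2-n})$ has mass $\lim\int_{\Sigma_s}\frac{n-1}{s}(f^2-1)$. Thus $2\int_{\Sigma_s}VH^b(1-v^{-1})$ tends to $\mass(b_v)-\mass(b)$. Integration in $s$ gives \eqref{eqQS2}.
\end{proof}

\subsection{Strategy of the proof of Theorem \ref{thmA}}\label{secStrategy}

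Let $(N,g)$ be a fill-in and choose a smooth $H'$ with $0<H'<H^g$. By Proposition \ref{propGlue}, a small change of $g$ gives a smooth metric on $M=N\cup E$ which has non-negative scalar curvature and equals $b_v$ on $E$. We denote this metric by $g$ as well.

Proposition \ref{propGraphs} provides graph coordinates $u$ for $(M,g)$. For each $O\in\mathrm{O}(n)$ it also provides graph coordinates $y_O$ for $(\bR^n,b)$ which are asymptotic to $Ox$. We choose the position of the reference that fits $u$ best on the shell. Let $L$ be the endomorphism of $TE$ which is the identity on the leaves and maps $\nu$ to $\nu/v$. It is an isometry from $b$ to $g$. For $p\in\bR^n$ set
\[
\bD(O,p)=\int_{E_*}\min\big\{1,\ |u-p-y_O|^2+|du\circ L-dy_O|^2\big\}\,d\mu^b .
\]
This function is continuous and constant for large $|p|$, so it attains its minimum $\bD$ at some $(O,p)$. We replace $u$ by $u-p$ and use $y=y_O$ as coordinates on $\bR^n$. In particular $b(y)$ denotes the matrix of $b$ in these coordinates. We set $\rho(y)=(1+|y|^2)^{-1/2}$.

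Let $M^\circ$ be the set where $du$ is invertible and $|z-\delta|<\frac12$, and let $M'$ be its subset where $|z-\delta|\leq\frac14$. On $M^\circ$ the symbol $\partial$ denotes derivatives in the coordinates $u$. Functions of $y$ are regarded as functions on $M^\circ$ by composing with $u$, and we set
\[
h=z-b(u).
\]
The map $u$ need not be injective on $M^\circ$. Since $z^{-1}$ is the Gram matrix of the $du^k$, a smooth function of $z$ with compact support in $\{|z-\delta|<\frac12\}$ extends by zero to a smooth function on $M$.

Choose such a function $\zeta$ with values in $[0,1]$, equal to $1$ for $|z-\delta|\leq\frac18$ and supported in $\{|z-\delta|\leq\frac14\}$. Note that $|h|\geq\frac1{16}$ on $M^\circ\cap\{\zeta<1\}$. The deformation is
\begin{equation}\label{eqDeform}
g'=g-\zeta\,(b_{ij}(u)-\delta_{ij})\,du^idu^j,\qquad \gtil=g'+t^2u^*\delta,\qquad \mutil=\mu^{g'} .
\end{equation}
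If $g=b$ and $u=y$, then $(\gtil,\mutil)$ has constant coefficients.

For an admissible function $w$ we define the energy
\[
\cE=\int_M|dw|^2_{\gbar}\,d\mu^g+\int_{M^\circ}w^2\big(\zeta|\partial h|^2+(1-\zeta)|\partial z|^2\big)\,d\mu^u .
\]
With $\vartheta=\min\{w,|w-1|\}$ we set
\[
\be^2=|\partial w|^2+w^2|\partial h|^2+\rho^2\big(w^2|h|^2+\vartheta^2\big)
\]
on $M'$, and $\be=0$ elsewhere. Let $\chi=\zeta\chi_0(w)$, where the cut-off function $\chi_0$ equals $1$ on $[\frac34,\frac54]$ and is supported in $[\frac12,\frac32]$.

The first lemma says that the energy also controls the undifferentiated terms.

\begin{lemma}\label{lmHardy}
We have $\int_{M'}\be^2\,d\mu^u\leq C\cE$. Further, $\rho w\leq C\be$ on $M'\cap\{\chi<1\}$, and
\[
|d\chi|_g+|d(\chi h)|_g+|d(\chi(w-1))|_g\leq C\be .
\]
\end{lemma}

The second lemma is the Taylor expansion of the deformation. Let
\[
\Phi=1+\zeta(V(u)-1),\qquad \cT(y,h)=\big(V\scal^b+\langle T,h\rangle_b\big)\sqrt{\det b}.
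\]

\begin{lemma}\label{lmExpand}
The weighted manifold $(M,\gtil,\mutil)$ is asymptotically flat, $S(\gtil,\mutil)$ is integrable, and $\mass(\gtil,\mutil)=\mass(g)-\mass(b)$. Its quadratic form satisfies $Q(w)\geq c\cE+J$, where
\[
J=\int_Mw^2\Phi\,\scal^g\,d\mu^g-\int_{M'}\zeta w^2\,\cT(u,h)\,d\mu^u .
\]
\end{lemma}

The density $\cT$ is supported in the shell. To estimate $J$ we need to know that $u$ is close to $y$ there.

\begin{lemma}\label{lmPosition}
We have
\[
\bD+\int_{E_*}\big((1-\chi)^2+\chi^2|h|^2+\chi^2(w-1)^2\big)\,d\mu^b\leq C(\cE+\cI).
\]
\end{lemma}

It then turns out that $J$ reproduces the last term of \eqref{eqQS2}, up to a small error.

\begin{proposition}\label{propSource}
For every admissible $w$,
\[
J\geq\int_{E_*}q(v-1)\,d\mu^b-C\eps(\cE+\cI).
\]
\end{proposition}

None of these statements assumes that $\cE$ or $\cI$ is small. Granting them, we can prove the theorem.

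\begin{proof}[Proof of Theorem \ref{thmA}]
For small $\eps$, Lemma \ref{lmExpand} and Proposition \ref{propSource} give
\[
Q(w)\geq c\cE-C\eps\cI+\int_{E_*}q(v-1)\,d\mu^b
\]
for all admissible $w$. The last two terms do not depend on $w$, so Lemma \ref{lmPMT} applies to $(M,\gtil,\mutil)$. It yields a $w$ with $Q(w)\leq\mass(b_v)-\mass(b)$. By \eqref{eqQS2}, for this $w$ we have
\begin{equation}\label{eqMain}
c(\cE+\cI)\leq\int_\Sigma V(H^b-H')\,d\mu^\gamma .
\end{equation}
Letting $H'\to H^g$ proves the inequality.

Suppose now that equality holds, and let $g$ again denote the original metric on $N$. We run the argument with $H'_j=(1-1/j)H^g$, and with metrics $g_j$ from Proposition \ref{propGlue} which converge to $g$ uniformly on $N$ and in $C^2$ on compact subsets of its interior. By \eqref{eqMain}, $\cE_j+\cI_j\to0$. The functions $v_j$ converge locally smoothly to the solution of \eqref{eqPar} with $H'=H^g$. This solution has $\cI=0$, so it equals $1$. After passing to a subsequence, the rotations $O_j$ converge, and hence so do the charts $y_j$. Call the limit chart $y$.

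Let $K=N\cup E_*$. The metrics $g_j$ are uniformly equivalent on $K$. By Lemmas \ref{lmHardy} and \ref{lmPosition} and the Poincar\'e inequality, $\chi_j\to1$ and $\chi_jh_j\to0$ in $H^1(K)$. Moreover $u_j\to y$ in measure on $E_*$.

Truncate the components of $u_j$ at the levels $\pm\ell$ and multiply by $\chi_j$. The resulting functions have gradients bounded by $C+\ell|d\chi_j|$. A subsequence therefore converges in $L^2(K)$ to a Lipschitz map, whose Lipschitz constant is independent of $\ell$. For large $\ell$ this map equals $y$ on $E_*$, so it never reaches the truncation levels. Hence $u_j$ converges in measure to a Lipschitz map $u$ with $u=y$ on $E_*$.

On the support of $\chi_j$ we have $|\hess u_j|\leq C(\be_j+1)$. So $\chi_j\,du_j\to du$ strongly in $L^2$ on compact subsets of the interior of $N$. In the limit we get $u^*b=g$, and
\[
\hess^gu^k=-(\Gamma^b)^k_{il}(u)\,du^idu^l
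\]
holds weakly. Thus $u$ is a smooth local isometry on the interior of $N$.

Consider $y^{-1}\circ u:N\to\bR^n$. It is the identity on $\Sigma$ and is open on the interior of $N$. Since $N$ is compact and $s$ has no local maximum on $E$, the interior of $N$ is mapped into $\Omega$. The map is then a proper local isometry to $\Omega$, hence a covering, hence an isometry. It extends to the boundaries. The converse statement is obvious.
\end{proof}

\subsection{Proof of Proposition \ref{propSource}}

On $E_*$ we work in the coordinates $y$. We write $D$ for derivatives in these coordinates, and $b$, $V$, $T$, $\beta$ without an argument are evaluated at $y$. Let $U$ be the map $u$ expressed in the chart $y$, and set
\[
X=U-y,\qquad F=DU\circ L,\qquad \bd=\min\{1,\ |X|+|F-I|\}.
\]
Then $\int_{E_*}\bd^2\,dy$ is comparable to $\bD$. On $\{\chi>0\}$ the matrices $F$ and $F^{-1}$ are bounded, and therefore
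\begin{equation}\label{eqDX}
|DX|\leq C(\bd+|v-1|),\qquad |\det DU|\leq Cv .
\end{equation}
Since $\mu^g=v\mu^b$ on $E$, Lemma \ref{lmHardy} gives
\begin{equation}\label{eqve}
\int_Ev\,\be^2\,d\mu^b\leq C\cE .
\end{equation}
We will often use that
\begin{equation}\label{eqFar}
1+v+v^{-1}\leq C\bi^2\quad\text{wherever } |v-1|\geq c .
\end{equation}

Let $\chi_1$ be a cut-off function which equals $1$ on $[0,\frac12]$ and is supported in $[0,1]$. We set $\xi=\chi\,\chi_1(|X|)$ on $E_*$, and $\xi=0$ on the rest of $M$. All errors will be measured by
\[
\br=\bd^2+\bi^2+v\be^2+1_{\{\xi<1\}}+1_{\{\chi>0\}}(w-1)^2 .
\]
Where $\xi<1$, at least one of $1-\chi$, $\chi|h|$, $\chi|w-1|$, $\bd$ is bounded below by $c$. So Lemma \ref{lmPosition}, \eqref{eqQS1}, and \eqref{eqve} show that
\begin{equation}\label{eqr}
\int_{E_*}\br\,dy\leq C(\cE+\cI).
\end{equation}

We claim that
\begin{equation}\label{eqCut}
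|X|\,|D\xi|+|X|\,|D(\xi w^2)|+|\xi w^2-1|\,|v-1|\leq C\br .
\end{equation}
On $\{\xi>0\}$ we have $|X|\leq\bd$, and both derivatives are bounded by $C(1+v)(\be+1_{\{|X|\geq1/2\}})$. If $\frac12\leq v\leq2$, then \eqref{eqCut} follows from the Cauchy--Schwarz inequality. Otherwise it follows from \eqref{eqFar} and $(1+v)\be\leq v\be^2+(1+v)^2/v$.

Next we claim that, on $\{\xi>0\}$,
\begin{equation}\label{eqT1}
\beta(U)|\det DU|=\beta+D_i(\beta X^i)+O(\br)
\end{equation}
and
\begin{multline}\label{eqT2}
\Phi\,\scal^b\,v\sqrt{\det b}-\zeta\,\cT(U,h)|\det DU|\\
=\Big(q(v-1)+\divg^b\big(2TX-V\scal^bX\big)\Big)\sqrt{\det b}+O(\eps\br).
\end{multline}
Suppose first that $\xi<1$ or $\bd+|v-1|\geq c$. By \eqref{eqDX}, each term is then $O(1+v)$ in \eqref{eqT1} and $O(\eps(1+v))$ in \eqref{eqT2}, while $1+v\leq C\br$. In the remaining case $\zeta=1$ and $\Phi=V(U)$, and we use Taylor's formula in $(X,DX,v-1)$. This gives \eqref{eqT1} at once. Since $z$ is the matrix of $b_v$ in the coordinates $U$, we have
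\[
h=2(v-1)\,\nu^\flat\otimes\nu^\flat-\cL_Xb
\]
to first order, where $\cL_X$ is the Lie derivative. The linear part of the left-hand side of \eqref{eqT2} is therefore $\sqrt{\det b}$ times
\[
q(v-1)+X(V)\scal^b-\divg^b(V\scal^bX)+2\langle T,\nabla X\rangle .
\]
The identity $\divg^bT=\frac12\scal^b\,dV$ turns this into the stated expression. The remainder carries a factor $\eps$, because $T$ and $\scal^b$ are $O(\eps)$ in $C^2$.

We now show that the rest of $M$ hardly covers the shell. Let $Z$ be the gradient of the Newtonian potential of $\beta$, so that $\divg Z=\beta$ and $|Z|\leq C\rho$. Near infinity $\chi=1$ and $u$ is a diffeomorphism. The divergence theorem on $M^\circ$ gives
\[
\int_{M'}\chi\,\beta(u)\,d\mu^u=\int_{\bR^n}\beta\,dy-\int_{M'}Z(u)\cdot\partial\chi\,d\mu^u\leq\int_{\bR^n}\beta\,dy+C\cE,
\]
since $\rho\leq C\be$ on $\{0<\chi<1\}$. On the other hand, $\beta$ vanishes on $\partial E_*$. So \eqref{eqT1}, an integration by parts, and \eqref{eqCut} give
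\[
\int_{M'}\xi\,\beta(u)\,d\mu^u\geq\int_{\bR^n}\beta\,dy-C(\cE+\cI).
\]
On $M'\cap\{\chi<1\}$ we have $w^2\beta(u)\leq C\be^2$. On $\{\chi=1\}$ we have $w\leq\frac32$ and $1-\xi=\chi-\xi$. Together with \eqref{eqBeta} this yields
\begin{equation}\label{eqSheets}
\int_{M'}(1-\xi)\zeta w^2|\cT(u,h)|\,d\mu^u\leq C\eps(\cE+\cI).
\end{equation}

Finally, $\Phi\,\scal^g\geq0$ on $M$, so the first integral in $J$ does not increase if we insert a factor $\xi$. By \eqref{eqT2}, \eqref{eqr}, and \eqref{eqSheets},
\[
J\geq\int_{E_*}\xi w^2\Big(q(v-1)+\divg^b\big(2TX-V\scal^bX\big)\Big)d\mu^b-C\eps(\cE+\cI).
\]
We integrate the divergence by parts. There is no boundary term, since $T$ and $\scal^b$ vanish on $\partial E_*$. By \eqref{eqCut} the resulting integral is $O(\eps(\cE+\cI))$, and so is the error made by replacing $\xi w^2$ with $1$ in the first term. This proves the proposition. \qed

\subsection{Proof of lemmas}

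\begin{proof}[Proof of Lemma \ref{lmHardy}]
The vector field $\rho^2y$ has length at most $\rho$ and divergence at least $(n-2)\rho^2$. Pull it back by $u$ and integrate by parts. This gives the Hardy inequality
\begin{equation}\label{eqHardy}
\int_{M^\circ}\rho^2\varphi^2\,d\mu^u\leq C\int_{M^\circ}|\partial\varphi|^2\,d\mu^u
\end{equation}
for Lipschitz $\varphi=O(r^{-\tau})$ supported in $\{|z-\delta|\leq\frac25\}$.

Recall that $|\partial b|\leq C\eps\rho$, and that $|h|\geq\frac1{16}$ where $\zeta<1$. So on $M'$ we have
\begin{gather*}
|\partial h|^2\leq2\big(\zeta|\partial h|^2+(1-\zeta)|\partial z|^2\big)+C\eps^2\rho^2|h|^2,\\
|\partial\zeta|\leq C(|\partial h|+\eps\rho|h|).
\end{gather*}
Let $\zeta_1(z)$ be a cut-off function which equals $1$ on $M'$ and is supported in $\{|z-\delta|\leq\frac25\}$. On $M'$ we have $|h|\leq\zeta|h|+(\zeta_1-\zeta)$. Applying \eqref{eqHardy} to $w\zeta h$ and to $w(\zeta_1-\zeta)$, we find that the finite number $I_0=\int_{M'}\rho^2w^2|h|^2d\mu^u$ satisfies
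\[
I_0\leq C\cE+C\eps^2I_0 .
\]
Hence $I_0\leq C\cE$, and then also $\int_{M'}w^2|\partial h|^2d\mu^u\leq C\cE$. Next apply \eqref{eqHardy} to $\zeta\vartheta$, and note that $\vartheta\leq16w|h|$ where $\zeta<1$. This bounds the last term of $\be^2$.

On $M'\cap\{\chi<1\}$, either $|h|\geq\frac1{16}$, or $|w-1|\geq\frac14$ and so $w\leq5\vartheta$. In both cases $\rho w\leq C\be$. The derivative bounds hold because $\frac12\leq w\leq\frac32$ on the support of $\chi$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lmExpand}]
The integrand in \eqref{eqMass} is linear in the deviation of $(g,\theta)$ from its limit, up to terms which are $O(r^{-2\tau-1})$ and have no flux at infinity. In the chart $u$ near infinity, where $\zeta=1$, we get
\[
\mass(\gtil,\mutil)=\mass(\gbar,\mu^g)-\mass(b+t^2dy^2,\mu^b).
\]
By \eqref{eqIter} this equals $\mass(g)-\mass(b)$.

Define $\cN$ on $M^\circ$ by
\begin{multline*}
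\cN\mu^u=S(\gtil,\mutil)\mutil-S(\gbar,\mu^g)\mu^g-\zeta(V-1)\scal^g\mu^g\\
+\zeta\big(\sA(z)(\partial z,\partial z)-\sA(z)(\partial h,\partial h)\big)\mu^u .
\end{multline*}
It vanishes outside $M'$. By \eqref{eqIter} and \eqref{eqA},
\begin{equation}\label{eqSplit}
S(\gtil,\mutil)\mutil=\Phi\,\scal^g\mu^g+(1-\zeta)\cA\,\mu^g+\big(\zeta\sA(z)(\partial h,\partial h)+\cN\big)\mu^u .
\end{equation}

The formula for $\cN$ makes sense for an arbitrary matrix function $z$ of $y$. It is a sum of terms which are either linear in the second derivatives or quadratic in the first derivatives of $(z,b,V)$, with coefficients depending smoothly on $(z,b,V)$. It vanishes identically when $(b,V)=(\delta,1)$. Substituting $z=b+h$, we get
\[
\cN=a_2^{ij}(y,h)\,\partial_i\partial_jh+a_2'(y,h)(\partial h,\partial h)+a_1^j(y,h)\,\partial_jh+a_0(y,h).
\]
The coefficients with index $k$ are $O(\eps\rho^{\tau+2-k})$. The same bounds hold for their derivatives in $h$, and a derivative in $y$ gains a factor $\rho$. In particular $\cN=O(r^{-2\tau-2})+a_0(y,0)$, and $S(\gtil,\mutil)$ will be integrable once we see that $a_0(y,0)$ has compact support.

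Let $\hat a^j=a_1^j-\partial_{y^i}a_2^{ij}$, where the derivative is taken at fixed $h$. Since $\zeta=1$ for $|h|<\frac1{16}$, Taylor's formula in $h$ gives
\begin{align*}
\hat a^j(y,h)&=\zeta\,\hat a^j(y,0)+O(\eps\rho|h|),\\
a_0(y,h)&=\zeta\big(a_0(y,0)+\partial_ha_0(y,0)h\big)+O(\eps\rho^2|h|^2).
\end{align*}
Set $Z^i=a_2^{ij}\partial_jh+\zeta\,\hat a^i(y,0)h$ and $a_*(y)=\partial_ha_0(y,0)-\partial_j\hat a^j(y,0)$. Using the bound on $\partial\zeta$ from the previous proof, we obtain
\begin{equation}\label{eqN}
\cN=\zeta\big(a_0(y,0)+a_*(y)h\big)+\partial_iZ^i+O\big(\eps(|\partial h|^2+\rho^2|h|^2)\big).
\end{equation}
The field $Z$ is supported in $M'$ and satisfies $|Z|\leq C\eps\rho^\tau(|\partial h|+\rho|h|)$. It has no flux at infinity.

To identify $a_0(y,0)$ and $a_*(y)$, let $h$ be small and compactly supported in $\bR^n$, so that $\zeta=1$. Let $Y_k$ and $\varkappa_k$ be the quantities of Lemma \ref{lmGraph} for the successive functions $ty^k$. Then
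\[
\cN dy=S(\gtil,\mutil)\mutil-V\scal^g\mu^g-\sA(z)(\partial h,\partial h)\,dy-\sum_k\big(\varkappa_k^2+2Y_k(\varkappa_k)\big)\mu^g .
\]
At $h=0$ the pair $(\gtil,\mutil)$ is constant. Also $\varkappa_k=0$, because $y$ are graph coordinates for $b$. Hence $a_0(y,0)=-V\scal^b\sqrt{\det b}$.

Now consider the first variation of the integral at $h=0$, which by \eqref{eqN} is $\int a_*h\,dy$. The first term does not contribute, since the linearization of $S$ at a constant pair is a divergence. The third term is quadratic. So is the integral of the fourth, because $\int Y_k(\varkappa_k)\,d\mu^g=-\int\varkappa_k^2\,d\mu^g$. Only the second term remains, and it gives $a_*h=-\langle T,h\rangle_b\sqrt{\det b}$. Thus the first term in \eqref{eqN} is $-\zeta\cT$.

We multiply \eqref{eqSplit} by $w^2$, integrate, and move the derivative from $Z$ to $w^2$. The form $\sA$ is uniformly positive on $M^\circ$, and $(\gtil,\mutil)$ is uniformly equivalent to $(\gbar,\mu^g)$. So
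\[
Q(w)\geq c\cE+J-C\eps\int_{M'}\be^2\,d\mu^u .
\]
By Lemma \ref{lmHardy} the last term can be absorbed.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lmPosition}]
We use the notation $U,X,F,\bd$ and the inequalities \eqref{eqDX}--\eqref{eqFar}, none of which depends on the present lemma. Integrals are over $E_*$ with respect to $dy$ unless indicated.

Suppose that $|d\varphi|_g\leq C\be$. Then $|\nabla^\top\varphi|\leq C\be$ and $|\partial_s\varphi|\leq Cv\be$. By \eqref{eqQS1} and \eqref{eqve} we get $\int_E\sigma^2|\partial_s\varphi|^2d\mu^b\leq C\cE$. If in addition $\varphi\to0$ at infinity, the one-dimensional Hardy inequality along the $s$-lines gives $\int\varphi^2\leq C\cE$. Applying this to $1-\chi$, $\chi h$, and $\chi(w-1)$ yields
\begin{equation}\label{eqRadial}
\int(1-\chi)^2+\chi^2|h|^2+\chi^2(w-1)^2\leq C\cE .
\end{equation}
It remains to estimate $\bD$.

Tangential derivatives are not controlled in $L^2$ where $v$ is small. We measure them with the convex function $\Psi(a)=\sqrt{1+a^2}-1$, which is comparable to $\min\{a,a^2\}$. For Lipschitz $\varphi$ with $|\varphi|\leq C$ we have
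\begin{equation}\label{eqPoinc}
\inf_{\varphi_0\ \mathrm{const}}\int|\varphi-\varphi_0|^2\leq C\int\sigma^2|\partial_s\varphi|^2+\Psi(|\nabla^\top\varphi|).
\end{equation}
Indeed, on $\{1\leq s\leq2\}$ the difference between $\varphi$ and its mean $\varphi_0$ is bounded by the Riesz potential of $|D\varphi|$. Jensen's inequality then bounds the integral of $\Psi(|\varphi-\varphi_0|)$ over this set by that of $C\Psi(|D\varphi|)$. Hardy's inequality in $s$ extends the estimate to $E_*$.

Distinguishing the cases $v\geq\frac12$ and $v<\frac12$, and using $\be\leq v\be^2+v^{-1}$ in the second, we find
\begin{equation}\label{eqPsi}
\Psi(\be)+\Psi(|v^{-1}-1|)+\sigma^2\big(v^2\be^2+(v-1)^2+|\nabla^\top v|^2\big)\leq C(v\be^2+\bi^2).
\end{equation}

We next differentiate $F$ on $\{\chi>0\}$. For a vector $Z$ let $\Xi(Z)=L^{-1}\nabla^g_ZL-\nabla^b_Z$. If $Z$ is tangent to a leaf, then $\Xi(Z)$ is the infinitesimal rotation in the plane of $\nu$ and $(v^{-1}-1)AZ$. For $Z=\partial_s$ it is the infinitesimal rotation in the plane of $\nu$ and $\nabla^\top((v-1)\lambda)$. In both cases its size is that of the second vector. Let $\Gamma$ be the Christoffel symbols of $g$ in the coordinates $u$. Then
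\[
D_ZF=-\Gamma(FL^{-1}Z,F\,\cdot)+F\,\Gamma^b(y)(Z,\cdot)+F\,\Xi(Z),
\]
and $\Gamma=\Gamma^b(U)+O(\be)$. The expression $\Gamma^b(y+X)(FZ,F\,\cdot)-F\Gamma^b(y)(Z,\cdot)$ is $O(\eps\bd|Z|)$, since it vanishes at $(X,F)=(0,I)$ and is $O(\eps)$ together with its derivatives. Hence
\begin{align*}
|\nabla^\top F|&\leq C\big(\be+|v^{-1}-1|+\eps\bd\big),\\
|\partial_sF|&\leq C\big(v\be+|v-1|+|\nabla^\top v|+\eps\bd\big).
\end{align*}
In the same way, the identity $F^T(b(U)+h)F=b(y)$ gives
\begin{equation}\label{eqOrth}
|F^TF-I|\leq C(|h|+\eps\bd).
\end{equation}

Set $\eta^2=\cE+\cI+\eps^2\bD$. By \eqref{eqPoinc} and \eqref{eqPsi}, $\chi F$ is within $C\eta$ of a constant matrix in $L^2$. By \eqref{eqRadial} and \eqref{eqOrth} this matrix is within $C\eta$ of some $O'\in\mathrm{O}(n)$. Thus
\[
\int\chi^2|F-O'|^2\leq C\eta^2 .
\]

Let $X'=U-O'y$. On $\{\chi>0\}$ we have
\[
|\nabla^\top X'|\leq C|F-O'|,\qquad |\partial_sX'|\leq C(|F-O'|+|v-1|).
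\]
For $k\in\bR^n$ with $|k|\leq1$ we apply \eqref{eqPoinc} to $\chi e^{ik\cdot X'}$. Together with \eqref{eqRadial} this gives
\[
\iint\big|e^{ik\cdot X'(y_1)}-e^{ik\cdot X'(y_2)}\big|^2\,dy_1dy_2\leq C\eta^2 .
\]
The mean of $|e^{ik\cdot a}-1|^2$ over $|k|\leq1$ is at least $c\min\{1,|a|^2\}$. So for a suitable $y_2$, the vector $p'=X'(y_2)$ satisfies
\[
\int\min\big\{1,\ |U-O'y-p'|^2+|F-O'|^2\big\}\leq C\eta^2 .
\]
In particular $|O'-I|^2\leq C(\eta^2+\bD)$.

By Proposition \ref{propGraphs}, the maps $y_{O'O}$ and $O'y_O$ differ by at most $C\eps|O'-I|$ in $C^1(E_*)$. The minimality of $\bD$ therefore gives
\[
\bD\leq\bD(O'O,p')\leq C\eta^2+C\eps^2(\eta^2+\bD)\leq C(\cE+\cI)+C\eps^2\bD ,
\]
and the last term can be absorbed.
\end{proof}

\section{Ricci-flat fill-ins}\label{secRF}

Let $\Omega$ be as before, and let $\gamma_0$ be the metric induced by $\delta$ on $\Sigma$.

\begin{maintheorem}\label{thmB}
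Every smooth metric $\gamma$ which is sufficiently close to $\gamma_0$ in $C^{10}$ is induced by a smooth Ricci-flat metric $b$ on $\overline\Omega$ with
\[
\|b-\delta\|_{C^8}\leq C\|\gamma-\gamma_0\|_{C^{10}} .
\]
We have
\[
\Lambda(\Sigma,\gamma)=\int_\Sigma H^b\,d\mu^\gamma,
\]
and up to isometry $(\overline\Omega,b)$ is the only fill-in which attains this supremum.
\end{maintheorem}

Once $b$ has been found it is itself a fill-in, and the last sentence is Theorem \ref{thmA} with $V=1$. To construct $b$ we use the Bianchi gauge as in \cite{Anderson}. We prescribe only the conformal class of the boundary metric, and let the Gauss equation determine the conformal factor.

The linearized problem is handled by the following lemma. Its proof combines the classical argument for the infinitesimal rigidity of convex surfaces with a dilation, which was used for exterior static problems in \cite{AH22}. Primes denote linearizations at $\delta$, and $\Pi=H\gamma_0-A$. The tensor $\Pi$ is positive definite.

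\begin{lemma}\label{lmRigid}
Let $h$ be smooth on $\overline\Omega$, with $\ric'(h)=0$ and $h^\top=0$ on $\Sigma$. Then $h=\cL_X\delta$ for a vector field $X$ vanishing on $\Sigma$.
\end{lemma}

\begin{proof}
After subtracting the Lie derivative of $\delta$ along a vector field which vanishes on $\Sigma$, we may assume that all components of $h$ vanish on $\Sigma$. Then $A'=\frac12(\partial_\nu h)^\top$.

The linearized Einstein operator $G'$ is formally self-adjoint. Its symbol is $\frac12|\xi|^2(h^\perp-(\tr h^\perp)\delta^\perp)$, where $\perp$ denotes restriction to $\xi^\perp$. Extend $h$ by zero. Then $G'(h)$ is the tensor $A'-H'\gamma_0$ times the surface measure of $\Sigma$.

The tensor $k=x^i\partial_ih$ also solves $G'(k)=0$ in $\Omega$, and $k^\top=2(x\cdot\nu)A'$ on $\Sigma$. Pairing $G'(h)$ with a smooth extension of $k$ gives
\[
\int_\Sigma(x\cdot\nu)\big(|A'|^2-(H')^2\big)=0 .
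\]
The quadratic form $(\tr A)^2-|A|^2$ on symmetric tensors is Lorentzian, and it is positive on the second fundamental form of $\Sigma$. The linearized Gauss equation reads $\langle\Pi,A'\rangle=0$, which says that $A'$ is orthogonal to $A$ for this form. Hence $|A'|^2>(H')^2$ wherever $A'\neq0$. Since $x\cdot\nu>0$, we conclude that $A'=0$.

So $G'(h)=0$ on all of $\bR^n$. Taking Fourier transforms we get $\hat h(\xi)^\perp=0$, which means that the linearized curvature tensor vanishes. Therefore $h=\cL_X\delta$ on $\bR^n$. On the connected set $E$ the field $X$ is a Killing field, and we subtract it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\cB g=-\divg^\delta g+\frac12d\tr^\delta g$, and define $\phi$ on $\Sigma$ by $e^{2\phi}=\tr^{\gamma_0}g^\top/\tr^{\gamma_0}\gamma$. We consider the system
\begin{equation}\label{eqBVP}
\begin{aligned}
\ric^g+\sym\nabla^g(\cB g)&=0&&\text{in }\Omega,\\
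\cB g=0,\qquad g^\top-e^{2\phi}\gamma&=0&&\text{on }\Sigma,\\
e^{2\phi}\big((H^g)^2-|A^g|^2\big)-\scal^\gamma+\phi&=0&&\text{on }\Sigma .
\end{aligned}
\end{equation}
The tensor $g^\top-e^{2\phi}\gamma$ is trace-free with respect to $\gamma_0$, so there are $n(n+1)/2$ boundary conditions. The pair $(g,\gamma)=(\delta,\gamma_0)$ is a solution.

Let $g$ be a solution close to $\delta$. By the Bianchi identity, $\omega=\cB g$ satisfies $\Delta^g\omega+\ric^g(\omega)=0$. It vanishes on $\Sigma$, so $\omega=0$ and $g$ is Ricci-flat. By the Gauss equation, the last condition then becomes
\[
-2(n-2)\Delta^\gamma\phi-(n-2)(n-3)|d\phi|^2+\phi=0 .
\]
The maximum principle gives $\phi=0$, so $g^\top=\gamma$.

We show that the linearization of \eqref{eqBVP} in $g$ is invertible. The interior operator is $-\frac12\Delta$. Freeze the coefficients at a boundary point, with index $0$ for the outward normal. Consider a solution $he^{\kappa\cdot x}$, where $\kappa_0=|\xi|$ and $\kappa_a=i\xi_a$ for some $\xi\neq0$. We insert a parameter $\ell\in[0,1]$ in front of the tangential derivatives. The principal boundary conditions then say that $h_{ab}=\varsigma\delta_{ab}$ and
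\begin{align*}
2\kappa_0h_{0a}&=\ell\kappa_a\big(h_{00}+(n-3)\varsigma\big),\\
\kappa_0\big((n-1)\varsigma-h_{00}\big)&=2\ell\kappa_ah_{0a},\\
\kappa_0\varsigma\tr\Pi&=2\ell\,\Pi^{ab}\kappa_ah_{0b}.
\end{align*}
Our problem has $\ell=1$. In this case the first two equations give $(n-2)\varsigma=0$. The third then gives $\Pi^{ab}\xi_a\xi_b\,h_{00}=0$, so $h=0$. Thus the problem is elliptic for every positive definite $\Pi$.

If $\Pi=\gamma_0$ and $\ell$ is arbitrary, the last two equations give $h_{00}=0$. The first then gives $(n-1+\ell^2(n-3))\varsigma=0$, and again $h=0$. We can therefore deform $\Pi$ to $\gamma_0$, and then $\ell$ to $0$, through elliptic problems. The final problem consists of Dirichlet conditions on one subbundle and Neumann conditions on its complement, up to lower order terms. So the index is zero.

Let $h$ be in the kernel. Then $h$ is smooth, and linearizing the argument above gives $\cB h=0$, $\ric'(h)=0$, and $h^\top=0$. By Lemma \ref{lmRigid}, $h=\cL_X\delta$ with $X=0$ on $\Sigma$. Since $\Delta X=-\cB h=0$, we get $h=0$.

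The implicit function theorem, with $g\in C^{8,\alpha}$ and $\gamma\in C^{9,\alpha}$, now gives a solution $b$ satisfying the stated estimate. It is smooth by elliptic regularity.
\end{proof}

Rescaled small geodesic balls converge smoothly to the Euclidean unit ball. So Theorem \ref{thmA} has the following consequence, for which no assumption on holonomy or stability is needed.

\begin{corollary}
In a Ricci-flat manifold, every sufficiently small geodesic ball around a given point has larger total mean curvature than any other fill-in of its boundary.
\end{corollary}

We end with an explicit value. Let $\sigma_1,\sigma_2,\sigma_3$ be the standard left-invariant forms on $S^3$, normalized so that $\sum\sigma_i^2$ is round of radius $2$.

\begin{corollary}
If $a_2/a_1$ is sufficiently close to $1$, then
\[
\Lambda\big(S^3,\ a_1^2(\sigma_1^2+\sigma_2^2)+a_2^2\sigma_3^2\big)=8\pi^2a_2(4a_1-a_2).
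\]
\end{corollary}

\begin{proof}
By scaling we may assume $a_1a_2=1$. Write $a_1^2=1+k$ and $f=k+1/\varrho$. The Taub--NUT metric
\[
f\big(d\varrho^2+\varrho^2(\sigma_1^2+\sigma_2^2)\big)+f^{-1}\sigma_3^2,\qquad \varrho=|x|^2/4\leq1,
\]
is smooth and Ricci-flat, induces the given boundary metric, and converges smoothly to $\delta$ as $k\to0$. Its level sets have area $16\pi^2\varrho^2f^{1/2}$. The total mean curvature of the boundary is therefore $16\pi^2\big(2-\frac{1}{2(1+k)}\big)$, and Theorem \ref{thmA} applies.
\end{proof}

\appendix

\section{Existence of graph coordinates}\label{secGraphs}

In this appendix we adapt the construction of \cite[Section 3]{WZ} to weighted manifolds.

\begin{proposition}\label{propGraphs}
There is $t=t(n)>0$ such that the following statements hold.
\begin{enumerate}
\item Every asymptotically flat $(M,g)$, with a chart $x$ in which $g_\infty=\delta$, has smooth graph coordinates $u$ with $u-x\in C^{3,\alpha}_{1-\tau}$.
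\item Let $b$ be a smooth metric on $\bR^n$ with $\|b-\delta\|_{C^5_{-\tau}}\leq\eps$ small. Then $b$ has graph coordinates $y_O=Ox+\varphi_O$ for each $O\in\mathrm{O}(n)$, and
\[
\|\varphi_O\|_{C^{5,\alpha}_{1-\tau}}\leq C\eps,\qquad \|\varphi_O-\varphi_{O'}\|_{C^{5,\alpha}_{1-\tau}}\leq C\eps|O-O'| .
\]
In particular $y_O$ is a diffeomorphism of $\bR^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
For a constant pair $(g,\mu)$ on $\bR^n$, linear functions solve $\varkappa=0$. The linearization at such a solution is elliptic with constant coefficients. It is an isomorphism from $C^{k+1,\alpha}_{1-\tau}$ to $C^{k-1,\alpha}_{-1-\tau}$, where for $n=3$ we restrict to functions vanishing at the origin \cite{Bartnik86}. By the implicit function theorem, every pair close to a constant one in $C^{k,\alpha}_{-\tau}$ has a solution which is linear modulo $C^{k+1,\alpha}_{1-\tau}$. It depends smoothly on the pair and on the linear function. Applying this $n$ times proves (2), since $\varphi_O=0$ for all $O$ when $b=\delta$.

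For (1) it is enough, by induction, to solve $\varkappa=0$ with $\phi-tx^k\in C^{3,\alpha}_{1-\tau}$ on an asymptotically flat $(M,g,\mu)$ with $g_\infty=\delta+O(t^2)$. Rescale the end and cut off the pair to a constant one inside the unit ball. The previous paragraph then gives a solution $\phi_\infty$ near infinity with the required asymptotics.

We next recall the gradient estimate, following Korevaar \cite{Korevaar}. On the graph of a solution $\phi$, let $\cL$ be as in the proof of Lemma \ref{lmGraph}. Then $\cL\phi=0$, and $\cL(W^{-1})\leq CW^{-1}$ by \eqref{eqJacobi}. Also $|\cL\psi|\leq C\|\psi\|_{C^2}$ for functions $\psi$ on $M$. Let
\[
\Psi=\psi+\frac{\phi-\sup\phi}{1+2\operatorname{osc}\phi},
\]
where $\psi$ is a cut-off function or $\psi=1$. At a positive interior maximum of $W(e^{K\Psi}-1)$ we get $K^2|d\Psi|_{\gbar}^2\leq C(K+1)$. But $|d\Psi|_{\gbar}$ is bounded below where $W$ is large. Taking $K$ large therefore bounds $W$ at the maximum.

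This gives an interior gradient estimate in terms of the oscillation, and a global one in terms of the oscillation and the boundary gradient. Large coordinate spheres have positive weighted mean curvature, so the usual barriers bound the boundary gradient. The continuity method then yields a solution $\phi$ on each large domain $\{r\leq R'\}$ with boundary values $\phi_\infty$, see \cite[Chapters 11--15]{GT} and \cite{Spruck}.

It remains to bound the height independently of $R'$. Let
\[
\omega=\kappa R\,(R/r)^{(n-2)/2},\qquad\text{so that}\qquad \Delta^\delta\omega=-\tfrac{(n-2)^2}{4}r^{-2}\omega .
\]
Inserting $\phi_\infty\pm\omega$ in the non-divergence form of the equation gives
\[
\pm\Big(\Delta^\delta\omega+O(t^2+\kappa^2+r^{-\tau})\,r^{-2}\omega\Big).
\]
So for $\kappa$ and $t$ small depending on $n$, and $R$ large, $\phi_\infty+\omega$ is a supersolution and $\phi_\infty-\omega$ is a subsolution on $\{r\geq R\}$. We may also assume that $|\phi_\infty|\leq2tr$ there, and that $\kappa-2t>2^{-(n-2)/2}\kappa+4t$.

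Suppose that the maximum $m$ of $\phi-\phi_\infty-\omega$ over $\{R\leq r\leq R'\}$ is positive. By the comparison principle it is attained at $r=R$. Then
\[
\max_{r=R}\phi\geq m+(\kappa-2t)R>m+(2^{-(n-2)/2}\kappa+4t)R\geq\max_{r=2R}\phi .
\]
This contradicts the maximum principle on $\{r\leq2R\}$. The lower bound is similar. Hence $|\phi-\phi_\infty|\leq\omega$ for $r\geq R$, and $\phi$ is bounded on the compact part by the maximum principle.

Letting $R'\to\infty$ along a subsequence, we obtain a global solution with the same bound. By the gradient estimate on rescaled annuli, $\phi-\phi_\infty$ solves a uniformly elliptic linear equation there. Schauder estimates give $\phi-\phi_\infty\in C^{3,\alpha}_{-(n-2)/2}\subset C^{3,\alpha}_{1-\tau}$.
\end{proof}

\section{A gluing result}\label{secGlue}

Here we attach the end of Lemma \ref{lmQS} to a fill-in without changing the end. We use \cite[Theorem 5]{BMN} in the following form. Suppose two metrics agree along the boundary of a compact manifold and have positive scalar curvature near it, and the first has strictly larger mean curvature. Then the first can be changed in an arbitrarily thin collar so that it equals the second near the boundary and still has positive scalar curvature in the collar. The construction given there makes the change arbitrarily small in $C^0$.

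\begin{proposition}\label{propGlue}
Let $(N,g)$ be a fill-in of $(\Sigma,\gamma)$, let $0<H'<H^g$, and let $v$ be as in Lemma \ref{lmQS}. Then $N\cup E$ carries a smooth metric of non-negative scalar curvature which equals $b_v$ on $E$. It can be chosen arbitrarily close to $g$, uniformly on $N$ and in $C^2$ on a given compact subset of the interior of $N$.
\end{proposition}

\begin{proof}
Let $-\Delta^g\varphi=1$ on $N$, with $\varphi=0$ on $\Sigma$. For small $\eta>0$ the metric $(1+\eta\varphi)^{4/(n-2)}g$ has positive scalar curvature, boundary metric $\gamma$, and mean curvature larger than $H'$. We replace $g$ by this metric.

Extend $b_v$ and its foliation smoothly to small negative $s$. The scalar curvature of the extension vanishes to infinite order at $s=0$. Let $\psi(-s)$ be a flat majorant of it, enlarged so as to be positive for $s<0$. We multiply the lapse on $\{s\leq0\}$ by the solution of
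\[
a'=K\big(\psi(-s)+1-a\big),\qquad a(0)=1 .
\]
Then $a\leq1$, and $a-1$ vanishes to infinite order at $0$. The leaves are mean convex, so by \eqref{eqLapse} the new extension has positive scalar curvature for small $s<0$ if $K$ is large.

As $s_0\to0^-$, the metric and mean curvature of the leaf $\Sigma_{s_0}$ converge smoothly to $\gamma$ and $H'$. We can therefore perturb $g$ slightly in $C^2$ so that its boundary metric is that of $\Sigma_{s_0}$. Its scalar curvature stays positive, and its mean curvature stays larger than that of $\Sigma_{s_0}$. Identify collars by Gaussian coordinates and apply the theorem quoted above. This joins $N$ smoothly to $\{s\geq s_0\}$. Finally, we absorb the thin layer $\{s_0\leq s\leq0\}$ into $N$ by a diffeomorphism which is supported near the boundary and almost isometric.
\end{proof}

\end{document}
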